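# Braid Groups on at Least Five Strands Do Not Act Properly on CAT(0) Cube Complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge5$ the braid group $B_n$ has no metrically proper action on a CAT(0) cube complex. The complex may be infinite dimensional and need not be locally finite. The same holds for the mapping class group of the closed surface of genus two.

## 1. Introduction

An action on a CAT(0) cube complex is *metrically proper* if, for each $R$, only finitely many group elements move a given vertex a distance at most $R$. Charney [Ch] and Wise [Wi] asked whether braid groups admit such actions; see also the introduction to [Ha].

Several related problems have been settled. Huang, Jankiewicz and Przytycki [HJP] and Haettel [Ha] proved that $B_n$ is not virtually cocompactly cubulated for $n\ge4$. Wu and Ye proved that braid groups are not in general virtually special [WY]. Genevois proved that in genus at least three a Dehn twist is elliptic in every action on a CAT(0) cube complex [Ge]. That obstruction is absent in genus zero, where twists survive in the homology of the pure braid group. Delzant and Py restricted the actions of Kähler groups on locally finite, finite dimensional complexes [DP]. Our main theorem makes no finiteness assumption on the complex.

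**Theorem 8.2.** *For $n\ge5$, no finite index subgroup of $B_n$ acts metrically properly on a CAT(0) cube complex.*

In the terminology of [Co], these groups fail Property PW. The proof does not cover $B_4$, and it does not rule out actions that are free without being metrically proper.

### 1.1. Structure of the Paper

Let $G$ be the pure mapping class group of the six-punctured sphere. We do not classify all orbits of halfspaces. It suffices to understand those crossed by a Dehn twist.

**Proposition 8.1.** *Let $\Omega$ be a transitive $G$-set with a commensurated subset that is crossed by a Dehn twist. Then $G$ does not act faithfully on $\Omega$.*

Given this, take a twist $t$ and a suitable element $g$ in the kernels of these finitely many orbits. The elements $t^kgt^{-k}$ then have bounded displacement.

Section 2 contains background. In Section 3 we group the curves whose twists cross a halfspace into weighted *clusters*. Each cluster has a *dilation* homomorphism. This is the analogue of the dilation function of an immersed wall in a tubular group [Wo1], [Wo2, §3], which detects infinite dimensional cubulations.

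Section 4 treats undilated clusters by Hodge theory on covers of moduli space. The methods come from Nori [No], Li [Li], Napier–Ramachandran [NR] and Delzant–Gromov [DG].

Sections 5–7 treat dilated clusters. We construct a holomorphic function on Teichmüller space whose level sets degenerate to infinite nodal curves, and restrict its translates under a twist to these level sets. The key step, Lemma 7.3, is a non-archimedean version of Heins's theorem on bounded functions on an end of a Riemann surface [He].

## 2. Background on Commensurated Sets and Moduli Space

### 2.1. Commensurated Sets

A subset $A$ of a $G$-set is *commensurated* if $A\triangle gA$ is finite for every $g$. If $G$ acts on a CAT(0) cube complex, the set $A$ of halfspaces containing a vertex $x$ is commensurated, and $|A\triangle gA|$ is twice the combinatorial distance from $x$ to $gx$.

Call a subgroup *virtually normal* if its normalizer has finite index.

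**Lemma 2.1.** *Nontrivial virtually normal subgroups of $G$ are nonabelian, and finitely many of them have nontrivial intersection. If the commutator subgroup of one of them fixes a point of a transitive $G$-set $\Omega$, then $\Omega$ is not faithful.*

*Proof.* The group $G$ is torsion free and embeds in $\operatorname{Aut}(\Pi)$, where $\Pi$ is a free point-pushing subgroup [FM]. Let $N\ne1$ be normal in a finite index subgroup $G'$. If $N\cap\Pi=1$, then $N$ centralizes $\Pi\cap G'$, and hence $\Pi$ by uniqueness of roots. This is impossible. So $N\cap \Pi$ is a nontrivial normal subgroup of the free group $\Pi\cap G'$, which gives the first two claims. For the last, intersect the finitely many conjugates of $[N,N]$. ∎

### 2.2. Moduli Space

Let $X=\mathcal M_{0,6}$, an affine threefold with fundamental group $G$ and universal cover $\widetilde X$. Its Deligne–Mumford compactification $\overline X$ has simple normal crossing boundary $D$.

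A *curve* is an isotopy class of essential simple closed curves, and distinct curves are *adjacent* if they are disjoint. A curve $\beta$ has a twist $t_\beta$, which is central in its stabilizer $G_\beta$. It also determines a component $D_\beta$ of $D$, whose open stratum has fundamental group $G_\beta/\langle t_\beta\rangle$.

Cover $\overline X$ by finitely many polydiscs in which $D=\{q_1\cdots q_r=0\}$. Estimates are always made on slightly smaller polydiscs that still cover. A *chart* is a component of the preimage of a polydisc in $\widetilde X$. It is labelled by a multicurve $\mu$, and has half-plane coordinates $\tau_\beta$ for $\beta\in\mu$ together with $3-r$ disc coordinates. Its stabilizer is generated by the $t_\beta$, acting by $\tau_\beta\mapsto\tau_\beta+1$.

Thin tubular neighbourhoods of the components of $D$ lift to sets $U_\beta\subset\widetilde X$, which meet only for equal or adjacent curves. Each $U_\beta$ is covered by charts whose labels contain $\beta$. Equivariantly choose smooth functions $y_\beta\ge0$ supported in $U_\beta$, with $y_\beta-\operatorname{Im}\tau_\beta$ smooth across $D_\beta$. Then $dd^cy_\beta$ is the lift of a smooth Thom form for $D_\beta$.

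Fix a Kähler form $\omega_0$ on $\overline X$ and a cohomologous Kähler form $\omega$ of Poincaré type on $X$. It is complete, has finite volume, and is comparable in each chart to a product of hyperbolic metrics. Norms and Laplacians refer to $\omega$. For a real function $u$ we have, with suitable normalizations,
$$dd^cu\wedge dd^cu\wedge\omega=\big((\Delta u)^2-|dd^cu|^2\big)\,d\mathrm{vol}.\tag{2.1}$$

**Lemma 2.2.** *Let $\Omega$ be a transitive $G$-set. Suppose a positive measure subset of $X$ is covered by closed irreducible algebraic subvarieties $V$ of positive dimension with the following property: the image of $\pi_1V_{\rm reg}$ in $G$ has a finite index subgroup whose commutator subgroup fixes a point of $\Omega$. Then $\Omega$ is not faithful.*

*Proof.* The Hilbert scheme has countably many components. So our subvarieties are Zariski dense in some irreducible family that dominates $X$. After shrinking the base, their smooth loci form a topological fibre bundle. The fundamental group of the total space has finite index image in $G$. Hence the image $N$ of $\pi_1V_{\rm reg}$ is virtually normal.

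Some cross-ratio is a nonconstant unit on $V$. It has no single-valued logarithm, so $N\neq1$. As $N$ is finitely generated, we can apply Lemma 2.1 to a characteristic subgroup of finite index. ∎

## 3. Clusters and Dilation

Let $\Omega$ be a transitive $G$-set with a commensurated subset $A$. For a curve $\alpha$ and $\sigma\in\Omega$, put
$$\epsilon(\alpha,\sigma)=\lim_{k\to+\infty}1_A(t_\alpha^k\sigma)-\lim_{k\to-\infty}1_A(t_\alpha^k\sigma).$$
Both sequences are eventually constant, and $\epsilon$ is $G$-invariant. Let $L(\sigma)=\{\alpha:\epsilon(\alpha,\sigma)\neq0\}$. We say that a twist *crosses* $A$ if $L(\sigma)\ne\emptyset$. A *cluster* of $\sigma$ is a connected component of $L(\sigma)$ in the curve graph. Fix $\sigma$, with stabilizer $H$.

For given $\alpha$, only finitely many $\langle t_\alpha\rangle$-orbits have $\epsilon\ne0$, and $G_\alpha$ permutes them. Thus, for $\alpha\in L(\sigma)$ and $K_\alpha=H\cap G_\alpha$, the product $K_\alpha\times\langle t_\alpha\rangle$ has finite index in $G_\alpha$. It follows that $H$ has finitely many orbits of curves in $L(\sigma)$, and finitely many orbits of edges at those curves.

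If $\beta$ is adjacent to $\alpha\in L(\sigma)$, then $t_\beta^n\sigma=t_\alpha^{rn}\sigma$ for some $n>0$ and a unique $r\in\mathbb Q$. We have $\beta\in L(\sigma)$ exactly when $r\neq0$. On a cluster $\Lambda$ define rational *weights* by $w_\beta=rw_\alpha$, with $w_\alpha$ having the sign of $\epsilon(\alpha,\sigma)$. Curves adjacent to $\Lambda$ but outside it have weight zero.

By finiteness there is an integer $N>0$, independent of $\sigma$, with the following property. For any path $\alpha_0,\dots,\alpha_m$ in a cluster,
$$t_{\alpha_0}^k\sigma=t_{\alpha_m}^{kw_{\alpha_0}/w_{\alpha_m}}\sigma\quad\text{if } kw_{\alpha_0}/w_{\alpha_i}\in N\mathbb Z\text{ for all }i<m.\tag{3.1}$$
The condition holds whenever $N^m$ divides $k$. Applying (3.1) to closed paths shows that the weights are well defined up to a common positive factor.

Let $H_\Lambda$ be the stabilizer of $\Lambda$ in $H$. The *dilation* $\kappa:H_\Lambda\to\mathbb Q_{>0}$ is defined by $w_{h\beta}=\kappa(h)w_\beta$. We call $\Lambda$ *dilated* if $\kappa$ is nontrivial. The cluster and its dilation are determined by $H$ and any one of its curves. For sufficiently divisible $k$,
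$$h\,t_\alpha^k\sigma=t_{h\alpha}^k\sigma=t_\alpha^{\kappa(h)k}\sigma.\tag{3.2}$$

**Lemma 3.1.** *If $L(\sigma)\ne\emptyset$, then $\epsilon(\cdot,\sigma)$ takes both signs.*

*Proof.* The homomorphism $g\mapsto|A\setminus gA|-|gA\setminus A|$ sends $t_\alpha$ to the sum of $\epsilon$ over the $\langle t_\alpha\rangle$-orbits. If only one sign occurred, we would obtain a class in $H^1(X;\mathbb R)$ whose residues are nonnegative and not all zero. The residue divisor is homologically trivial in $\overline X$, yet it pairs positively with $\omega_0^2$. ∎

## 4. Undilated Clusters

Let $\Lambda$ be undilated, so that it has finitely many weights. Choose $M>0$ with $m_\beta=M/w_\beta\in N\mathbb Z$ for all $\beta\in\Lambda$. By (3.1), the point $\sigma_j=t_\beta^{jm_\beta}\sigma$ is independent of $\beta$. It is fixed by $H_\Lambda$. The weights of $\sigma_j$ and $\sigma$ agree around each $\beta\in\Lambda$, so the group
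$$J=\langle H_\Lambda,\ t_\beta^{m_\beta}:\beta\in\Lambda\rangle$$
preserves $\Lambda$ and its weights. It translates the sequence $(\sigma_j)$ through a homomorphism $\chi:J\to\mathbb Z$ with kernel $H_\Lambda$. In particular $[J,J]$ fixes $\sigma$. If $J$ has finite index, then $\Omega$ is not faithful, by Lemma 2.1.

Let $Y=\widetilde X/J$, and let $U\subset Y$ be the image of $\bigcup_{\beta\in\Lambda}U_\beta$. The map $U\to X$ has bounded degree. Filling in the boundary divisors gives an orbifold $\overline U$, in which the divisors corresponding to $\Lambda$ are compact.

**Proposition 4.1.** *Suppose $J$ has infinite index. Then the weights of $\Lambda$ have constant sign. With $f=\sum_\Lambda|w_\beta|y_\beta$, there is a pluriharmonic function $q=f+\psi$ on $Y$ such that:*

1. *$\psi$ is bounded on each chart whose stabilizer is virtually contained in $J$;*
2. *$d\psi$ is square integrable on each set $\{a<\psi<b\}$;*
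3. *for each $a$, one of the functions $v=(\psi-a)^\pm$ has $dv$ in the $L^2$-closure of $\{d\varphi:0\le\varphi\in C_c^\infty(Y)\}$.*

*Proof.* We may assume some weight is positive. For now let $f$ be the sum over the positive weights only, and put $\Theta=dd^cf$. The residue divisor of $M\chi$ is a difference $C_+-C_-$ of compact effective divisors. It is cohomologically trivial on $\overline U$, and $\Theta$ represents $C_+$. Therefore
$$I=\int_Y\Theta^2\wedge\omega=C_+\cdot C_+\cdot[\omega_0]=C_+\cdot C_-\cdot[\omega_0]\ge0.$$
Since $\Lambda$ is connected, $I>0$ if both signs occur.

The function $\Delta f$ lies in $L^1\cap L^\infty$. Put $\psi_\varepsilon=(\varepsilon-\Delta)^{-1}\Delta f$, so that $\Delta(f+\psi_\varepsilon)=\varepsilon\psi_\varepsilon$. As $Y$ is complete and has infinite volume, it has no nonzero $L^2$ harmonic functions. Thus $\|\varepsilon\psi_\varepsilon\|_2\to0$.

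Adding a compactly supported function to $f$ does not change $I$, and $C_c^\infty$ is a core for $\Delta$. So (2.1) gives
$$\|dd^c(f+\psi_\varepsilon)\|_2^2=\|\varepsilon\psi_\varepsilon\|_2^2-I.$$
Hence $I=0$, the sign is constant, and the left side tends to zero.

For a bounded nondecreasing Lipschitz function $\phi$ with $\phi(0)=0$, testing the equation gives
$$\int\phi'(\psi_\varepsilon)|d\psi_\varepsilon|^2\le\int\phi(\psi_\varepsilon)\Delta f.\tag{4.1}$$
So the energy on $\{a<\psi_\varepsilon<b\}$ is at most $C(b-a)$. The Poincaré inequality for truncations now bounds $\psi_\varepsilon-c_\varepsilon$ locally in weak $L^1$, for suitable constants $c_\varepsilon$. Also $|\varepsilon\psi_\varepsilon|\le\|\Delta f\|_\infty$. Elliptic estimates give a subsequence converging in $C^1_{\rm loc}$ to a function $\psi$. It satisfies (2), and $f+\psi$ is pluriharmonic.

For (1), pass to a finite cover of the polydisc. On almost every coordinate disc transverse to the boundary, $\psi_\varepsilon$ has finite energy. So its Laplacian has no mass at the puncture, and along a subsequence it converges in $L^1$ to $-\Theta$. By the Poisson–Jensen formula, $\psi$ is bounded on these discs. Since $\psi$ is pluriharmonic up to a smooth potential, it extends smoothly across the boundary.

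For (3), suppose $c_\varepsilon+a\ge0$ along a subsequence. Apply (4.1) to $\phi(x)=\min((x-c_\varepsilon-a)^+,k)$. The functions $\phi(\psi_\varepsilon)$ are nonnegative and belong to $W^{1,2}(Y)$. Their limiting energies are at most $\int(\psi-a)^+|\Delta f|$, which is finite by (1). Let $\varepsilon\to0$ and then $k\to\infty$. If instead $c_\varepsilon+a\le0$, use negative parts. ∎

**Proposition 4.2.** *If $\sigma$ has two distinct undilated clusters, then $\Omega$ is not faithful.*

*Proof.* Call them $\Lambda$ and $\Lambda'$. We may assume that $J$ and $J'$ have infinite index. Let $q$ and $q'=f'+\psi'$ be given by Proposition 4.1.

For large $b$, the set $B=U\cap\{b\le q\le b+1\}$ has compact closure in $\overline U$. On that closure, $\partial q$ defines a nonsingular foliation transverse to the boundary strata. Let $\widehat B$ be the preimage of $B$ in $(\bigcup_\Lambda U_\beta)/(J\cap J')$. The map $\widehat B\to\widetilde X/J'$ is proper and has bounded multiplicity. The clusters are neither equal nor adjacent, so $q'=\psi'$ on $\widehat B$.

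Choose an interior point of $\widehat B$, let $a$ be the value of $q'$ there, and take $v=(q'-a)^\pm$ as in (3). It is plurisubharmonic and nonconstant on $\widehat B$. Let $S=\eta(q)\,dq\wedge d^cq$, where $\eta\ge0$ is a bump function on $(b,b+1)$. This form is closed and bounded. For $0\le\varphi\in C_c^\infty(\widetilde X/J')$,
$$\int_{\widehat B}S\wedge d\varphi\wedge d^cv\wedge\omega=-\int_{\widehat B}\varphi\,S\wedge dd^cv\wedge\omega\le0.$$
Letting $d\varphi\to dv$ shows that $\partial q\wedge\partial q'$ vanishes on an open set, hence everywhere. Thus $q'$ is constant on leaves.

Take a leaf $\mathcal L\subset\widehat B$ on which $v>0$ and $dv\ne0$. Choose smooth transverse vector fields on $\overline B$, tangent to the strata, on which $2i\,\partial q$ takes the values $1$ and $i$. Their flows give a local diffeomorphism
$$\Psi:\mathcal L\times\{|\zeta|<r\}\to\widehat B$$
that takes each $\mathcal L\times\{\zeta\}$ to a leaf. Here $q\circ\Psi=\text{const}+\operatorname{Im}\zeta$, and $q'\circ\Psi$ is a harmonic function of $\zeta$.

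Suppose $\Psi$ fails to be injective for every $r$. Then this harmonic function has arbitrarily small real periods. So $q'=c_1q+c_2$ on $\widetilde X$, with $c_1\neq0$. In a chart labelled by a single curve $\alpha\in\Lambda$, this makes $\psi'$ unbounded and periodic in $\tau_\alpha$. If a power of $t_\alpha$ lies in $J'$, this contradicts (1). Otherwise it contradicts (2).

So $\Psi$ is injective for small $r$. Since $dv\in L^2(\widehat B)$, Fubini's theorem shows that almost every nearby leaf has finite $\omega_0$-volume. The corresponding leaves in the compact set $\overline B$ are therefore compact. Their images in $\overline X$ are algebraic, and their fundamental groups lie virtually in $J$. Apply Lemma 2.2. ∎

**Proposition 4.3.** *Suppose $\Omega$ is faithful and a twist crosses $A$. After changing $A$, we may assume that $L(\sigma)$ is nonempty and that all its clusters are dilated.*

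*Proof.* By Proposition 4.2 we need only consider the case of exactly one undilated cluster $\Lambda$. Its sign is constant, so Lemma 3.1 provides a dilated cluster $\Lambda'$.

Now $H=H_\Lambda$ is normal in $J$. Thus $\theta(g\sigma)=g\sigma_1$ defines a $G$-automorphism of $\Omega$. For the commensurated set $A\triangle\theta^{-1}A$, the set of crossing curves is $L(\sigma)\triangle L(\sigma_1)$. Clusters are determined by $H$ and one curve, so this is a union of dilated clusters.

If it were empty, a curve $\beta\in\Lambda'$ would lie in every $L(\sigma_j)$. By finiteness, $\sigma_j=t_\beta^k\sigma$ for some $j,k\ne0$. For $h\in H_{\Lambda'}$ and all $n$ we would get $t_{h\beta}^{nk}\sigma=\sigma_{nj}=t_\beta^{nk}\sigma$. Then $\kappa(h)=1$, a contradiction. ∎

## 5. A Bounded Pluriharmonic Function

**In Sections 5–7 we assume that $L(\sigma)$ is nonempty and all its clusters are dilated.**

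Now let $Y=\widetilde X/H$, and let $U$ be the image of $\bigcup_{\beta\in L(\sigma)}U_\beta$. Dilation enters through the following inequality.

**Lemma 5.1.** *For $\psi\in C_c^\infty(Y)$ we have $\|\psi\|_{L^2(U)}\le C\|d\psi\|_{L^2(Y)}$.*

*Proof.* Fix $\alpha\in L(\sigma)$ and $x\in\widetilde X$. Let $a(k)$ be the average of $\psi$ on a small ball about $t_\alpha^kx$. Then $\|a(\cdot+1)-a\|_{\ell^2}\le C\|d\psi\|$. Consequently
$$\|a(n\,\cdot)\|_{\ell^2}=n^{-1/2}\|a\|_{\ell^2}+O_n(\|d\psi\|).$$

By (3.2) there are distinct positive integers $n,n'$ and $h\in H$ such that $t_\alpha^{nk}x$ and $t_\alpha^{n'k}hx$ have the same image in $Y$ for all $k$. The translates of a fixed path from $x$ to $hx$ have bounded overlap in $Y$. Hence $\|a(n\,\cdot)-a(n'\cdot)\|_{\ell^2}\le C\|d\psi\|$. Since $n\ne n'$, we obtain $\|a\|_{\ell^2}\le C\|d\psi\|$.

Finitely many images of charts cover $U$, and each is virtually an infinite cyclic cover generated by such a twist. The Poincaré inequality controls $\psi$ where the $\operatorname{Im}\tau_\beta$ are bounded. Hardy's inequality in each $\operatorname{Im}\tau_\beta$ controls the rest. ∎

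In a chart whose label meets a cluster, write $\tau=\sum_\beta w_\beta\tau_\beta$. On overlaps these functions differ by bounded amounts.

**Proposition 5.2.** *There is a pluriharmonic function $u:Y\to(0,1)$ such that $u(t_\alpha^kx)-1_A(t_\alpha^{-k}\sigma)\to0$ as $|k|\to\infty$, for all $\alpha\in L(\sigma)$ and $x\in\widetilde X$.*

*Proof.* Put $s=\log(1+\sum_{L(\sigma)}y_\beta)$. Its differential is bounded and supported in $U$.

We first build a model function $u_0$. The lifts to $Y$ of a polydisc correspond, through $Hg\mapsto g^{-1}\sigma$, to the orbits of its twist group on $\Omega$. On a lift whose label meets $L(\sigma)$, use
$$\vartheta\Big(\operatorname{Re}\tau\Big/\sum|w_\beta|\operatorname{Im}\tau_\beta\Big),$$
where $\vartheta$ decreases from $1$ to $0$ across $[-1,1]$. Every other orbit is almost contained in $A$ or in its complement, and we use the constant $1$ or $0$ accordingly. On a finite orbit meeting both sets, choose either constant. Patch with a partition of unity on $\overline X$.

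The local functions vary or disagree only in two places: on finitely many finite degree components of overlaps, and in finitely many regions $|\operatorname{Re}\tau|\le C(1+\sum_{L(\sigma)}y_\beta)$. Thus $du_0$ is bounded, and the part of its support in $\{s\le R\}$ has volume $O(1+R)$. With $\varrho=e^{-\varepsilon s}$, this gives $\|\varrho\,du_0\|^2\le C/\varepsilon$.

Solve the Dirichlet problem with boundary values $u_0$ on the members of an exhaustion, and write a solution as $u_0+\psi$. Testing against $\varrho^2\psi$ gives
$$\|d(\varrho\psi)\|^2\le\|\psi\,d\varrho\|^2+\|\varrho\,du_0\|\big(\|d(\varrho\psi)\|+\|\psi\,d\varrho\|\big).$$
By Lemma 5.1, $\|\psi\,d\varrho\|\le C\varepsilon\|d(\varrho\psi)\|$. So a subsequential limit $u:Y\to[0,1]$ is harmonic and, for all small $\varepsilon$, satisfies
$$\|\varrho\,du\|^2+\|\varrho(u-u_0)\|_{L^2(U)}^2\le C/\varepsilon.$$
The second term and Harnack's inequality give the asserted limits. In particular $u$ is nonconstant, so $0<u<1$.

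Finally, (2.1), Stokes' theorem and completeness give
$$\|\varrho\,dd^cu\|^2\le C\big\||d\varrho|\,|du|\big\|^2\le C\varepsilon.$$
Let $\varepsilon\to0$. ∎

Choose a holomorphic function $F$ from $\widetilde X$ to the upper half-plane with $\arg F=\pi u$. Elements of $H$ multiply $F$ by positive constants.

**Lemma 5.3.** *The weights of a cluster $\Lambda$ have constant sign. Suppose they are positive. Then $F$ is invariant under $K=\ker\kappa$. On any finite collection of charts whose labels meet $\Lambda$, there are constants $\lambda_T>0$ such that*
$$F/\lambda_T=(1+o(1))\,\tau\quad\text{uniformly on }\{|\tau-iT|\le T/2\},\text{ as }T\to\infty.$$

*Proof.* Let $\alpha\in\Lambda$ and $\beta$ belong to the label of a chart. Some element $t_\beta^nt_\alpha^{-nw_\beta/w_\alpha}$ lies in $H$. With $\tau$ and the remaining coordinates fixed, $u$ is therefore a bounded harmonic function on an annulus with coordinate $e^{2\pi i\tau_\beta/n}$.

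The period of $d^cu$ is the same on all these annuli, and their moduli are unbounded. So the period vanishes. By its Laurent expansion, $\log F$ is within $O(e^{-cR})$ of a constant on the part of the annulus where $\operatorname{Im}\tau_\alpha,\operatorname{Im}\tau_\beta\ge R$.

If $w_\alpha w_\beta<0$, each annulus is half-infinite and $\tau$ ranges over $\mathbb C$. The limit of $u$ along the annuli is a bounded harmonic function of $\tau$, hence constant. This contradicts the two limits in Proposition 5.2. So the sign is constant.

Assume it is positive. When the other coordinates lie in a compact set, the Poisson formula and Proposition 5.2 give $\pi u-\arg\tau_\alpha\to0$ as $\tau_\alpha\to\infty$. At a general point, choose $\alpha$ to maximize $w_\alpha\operatorname{Im}\tau_\alpha$, and slide along the annuli until the other imaginary parts are at most $R$. Letting $R$ be large shows that $\arg(F/\tau)\to0$ uniformly as $\operatorname{Im}\tau\to\infty$.

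Interior estimates on discs and annuli now show that $\log(F/\tau)$ has oscillation $o(1)$ on the stated region in one chart. The constants match on overlaps, and $\Lambda$ is connected. Finally, comparing a chart with its translate by an element of $K$ shows that this element multiplies $F$ by $1$. ∎

## 6. Degenerating Leaves

Fix a cluster $\Lambda$ and $\alpha\in\Lambda$. Replacing $A$ by its complement if necessary, assume the weights are positive and $w_\alpha=1$. The group $Q=H_\Lambda/K$ is free abelian of some rank $\rho\ge1$.

### 6.1. The Dual Graph

Fix an embedding of $\overline X$ by a sufficiently ample divisor. A *slice* is a hyperplane section $Z$ transverse to all strata of $D$. By the Lefschetz theorem, $K_\beta$ determines a compact connected Riemann surface $\Sigma_\beta$, branched over $Z\cap D_\beta$.

The marked points of $\Sigma_\beta$ correspond to adjacent curves. Those corresponding to curves in $\Lambda$ are paired to form nodes. Let $\Gamma$ be the resulting connected dual graph, with vertex set $\Lambda/K$. The group $Q$ acts on it freely and cocompactly. For an edge $e$ from $\beta$ to $\gamma$, let $n$ be the least positive integer with $t_\gamma^nt_\beta^{-nw_\gamma/w_\beta}\in K$. Give $e$ the length $\ell_e=1/(nw_\gamma)$, which is independent of its orientation.

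Normalize $F$ by $\lambda_T$, and let $|\zeta-iT|\le1$. By the *leaf* we mean the part of $\{F=\zeta\}/K$ in the regions of Lemma 5.3. We fill in the divisors of weight zero, along which the ramification is finite.

By Rouché's theorem, wherever $w_\beta\operatorname{Im}\tau_\beta\ge\varepsilon T$ the leaf is a graph over the coordinates other than $\tau_\beta$. Consequently, over any finite subgraph of $\Gamma$ and for large $T$, its intersection with $Z$ consists of:

- a *core* for each vertex $\beta$, converging to $\Sigma_\beta$ with small discs about its nodes removed;
- a *neck* for each edge $e$, which is an annulus of modulus $(\ell_e+o(1))T$.

This holds uniformly as $Z$ ranges over a compact family $\mathcal Z$ of slices.

Give the edges of $\Gamma$ conductances $1/\ell_e$. Let $v_p$ denote the $p$-adic valuation.

**Lemma 6.1.** *There is a positive harmonic function $\Phi$ on $\Gamma$ with $\Phi\circ h=\kappa(h)^{-1}\Phi$. Let $(X_n)$ be the random walk transformed by $\Phi$. Almost surely $\Phi(X_n)\to\infty$, and for some fixed prime $p$ we have $v_p(w_{X_n})\to-\infty$. Shift-invariant events have probability $0$ or $1$.*

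*Proof.* Conductances scale by $\kappa$. So the transition operator on functions transforming by $\kappa^{-1}$ is adjoint to the operator on $Q$-invariant functions. Its Perron eigenvalue is therefore $1$, which gives $\Phi$.

The transformed chain is $Q$-invariant, and $1/\Phi$ is a nonconstant harmonic function for it. By Jensen's inequality, $\log\Phi$ has strictly positive drift. Since $\Phi\asymp1/w$, the function $\log w=\sum_p v_p(w)\log p$ has negative drift. This is a finite sum, so some $v_p(w)$ has negative drift. The last assertion is the Choquet–Deny theorem, applied to the induced walk on a $Q$-orbit. ∎

Fix this prime. Let $\Gamma_a$ be the component containing $\alpha$ of the subgraph spanned by $\{v_p(w)\le a\}$. We take $a$ large enough that $\Gamma_a$ contains $\{v_p(w)\le0\}$, which is possible because $Q$ is free abelian and acts cocompactly. Then $\Gamma_a$ is invariant under $Q_0=\ker(v_p\circ\kappa)$. From each vertex of $\Gamma_a$, the chain has positive probability of staying in $\Gamma_a$ forever. Let $\widetilde\Gamma_a$ be the component of its preimage in $\Lambda$ that contains $\alpha$.

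### 6.2. Twisting the Function

Choose integers $k_j$ congruent to $p^{a+v_p(N)}$ modulo $p^j$ and divisible by the prime-to-$p$ part of $j!$. Redefine
$$\sigma_j=t_\alpha^{k_j}\sigma,\qquad F_j=F\circ t_\alpha^{-k_j}.$$
Thus $F_j$ is the function of Section 5 for $\sigma_j$.

For each $\beta\in\widetilde\Gamma_a$ and all large $j$, (3.1) gives $\sigma_j=t_\beta^{k_j/w_\beta}\sigma$. Hence $\sigma_j$ has the same weights as $\sigma$ around $\beta$. Also, each element of $K$ preserving $\widetilde\Gamma_a$ fixes $\sigma_j$ for large $j$, and so preserves $F_j$. Therefore, for large $j$, $F_j$ is single-valued on the leaf over any given finite subgraph of $\Gamma_a$.

Say that two points of $\Omega$ *agree at* $\beta$ if $\beta$ is a crossing curve for both and their stabilizers in $G_\beta$ are commensurable. They then have the same weight ratios around $\beta$.

**Lemma 6.2.** *There is a path $\pi=(\alpha_0,\dots,\alpha_m)$ in $\Lambda$, with $\alpha_0=\alpha$, such that for all large $j$ the points $\sigma$ and $\sigma_j$ agree at $\alpha_0,\dots,\alpha_{m-1}$ but not at $\alpha_m$. The stabilizers of $\sigma_j$ in the groups $G_{\alpha_i}$ are eventually independent of $j$.*

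*Proof.* Agreement at all curves of the cluster within distance $R$ of $\beta$ is a $G_\beta$-invariant equivalence relation. Let $E_R(\beta)$ be the class of $\sigma$. Let $e_R>0$ generate $\{k:t_\alpha^k\sigma\in E_R(\alpha)\}$. By (3.1), $e_R$ divides $N^R$.

The set $E_R(\alpha)$ meets each $\langle t_\alpha\rangle$-orbit in at most one $\langle t_\alpha^{e_R}\rangle$-orbit. The number of orbits it meets is bounded by a constant $n$. The collection of these orbits is constant for $R\ge R_0$.

We claim that $v_p(e_R)$ is unbounded. Let $\beta=h\alpha$, with $h\in H_\Lambda$, be at distance $l$ from $\alpha$, and take $R\ge R_0+l$. Every point of $E_R(\beta)\subset E_{R-l}(\alpha)$ has a $t_\alpha$-translate in $E_{R+l}(\alpha)$. So $E_R(\beta)$ is a union of some number $n_1$ of orbits of $t_\alpha^{e_{R+l}}$.

This set also equals $hE_R(\alpha)$, so it is a union of $n_2\le n$ orbits of $t_\beta^{e_R}$. On it, $t_\beta^k=t_\alpha^{\kappa(h)k}$ for sufficiently divisible $k$. Counting the orbits of this permutation in two ways gives
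$$e_{R+l}=\kappa(h)\,e_R\,n_1/n_2.$$
Since $v_p(\kappa(h))$ can be arbitrarily large, the claim follows.

For some $R$, therefore, $\sigma_j\notin E_R(\alpha)$ for all large $j$. The integers $k_j$ are eventually constant modulo $N^R$. Take a shortest path to a curve of disagreement. By (3.1), any two of the later $\sigma_j$ differ by a power of $t_{\alpha_i}$, which gives the last assertion. ∎

Suppose $h\in H_\Lambda$ preserves $\widetilde\Gamma_a$, and $\kappa(h)$ is congruent to $1$ modulo a sufficiently high power of $p$. Then $h^{-1}\sigma_j=t_\alpha^{k_j/\kappa(h)}\sigma$ for large $j$, and the exponent is congruent to $k_j$ modulo $N^m$. So Lemma 6.2 also holds along $h\pi$, with conjugate stabilizers. We call such an $h$ *admissible*. If $\rho\ge2$, then $Q_0\neq1$, and there is an admissible $h$ with $\kappa(h)<1$. Its powers are admissible too.

## 7. Bounded Functions on the Leaves

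Choose $T_j\to\infty$ fast enough that the asymptotics of Section 6 hold for $F$ and $F_j$, with errors tending to zero, on any fixed finite collection of charts. We can arrange this for two values of $a$ at once. Choose arbitrary sequences $Z_j\in\mathcal Z$ and $|\zeta_j-iT_j|\le1$.

Limits in $j$ are taken along a fixed nonprincipal ultrafilter, and "almost all $j$" refers to it. For a sequence $\lambda$ of complex numbers put
$$v(\lambda)=\lim\frac{-\log|\lambda_j|}{2\pi T_j}.$$
The sequences with $v>-\infty$, modulo those with $v=+\infty$, form a complete algebraically closed valued field $\mathbb K$.

Let $f=(f_j)$ be a sequence of holomorphic functions on the sliced leaves. For a vertex $x$, let $s_x(f)$ be the valuation of the sequence of suprema of $|f_j|$ on its core. For a point $x$ of an edge, use the circle at the corresponding position on the neck. The *star* of a vertex consists of its core and the adjoining necks.

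**Lemma 7.1.** *Suppose $f$ is defined on the star of $\beta$, with $s(f)$ bounded below. Then $s$ is concave on edges, and $s_\beta$ is at least the $1/\ell_e$-weighted average of the values at the far ends.*

*If $s_\beta<\infty$, then on the open star $s$ is continuous and piecewise linear with integer slopes. For almost all $j$, the number of zeros of $f_j$ converging to a point is minus the sum of the outgoing slopes there. Moreover $s(ff')=s(f)+s(f')$.*

*The same statements hold on any fixed finite cover of the star.*

*Proof.* Concavity is the three circles theorem. Seen from the core, the harmonic measure of the far end of a neck is asymptotically proportional to $1/\ell_e$. The two constants theorem gives the inequality.

Suppose $s_\beta<\infty$. Divide $f_j$ by its supremum on the core. By the three circles theorem, these functions converge to a nonzero meromorphic function on $\Sigma_\beta$. This gives continuity and finiteness.

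At a point of an edge where $s$ is differentiable, apply Cauchy's estimates on neighbouring circles. They show that the slope is an integer $n$ and that the $n$th Laurent term dominates the sum of the others. The argument principle now counts the zeros. Additivity follows from these descriptions of the leading terms. ∎

In particular, if $s\ge0$ on the star of $\beta$, then $s_\beta\ge c\,s_\gamma$ for each neighbour $\gamma$. We call this the *Harnack inequality*.

Let $g=(g_j)$ be the restriction of the normalized functions $F_j$ to the leaves of $F$. It is defined over $\Gamma_a$, and $g_j=O(T_j)$, so $s(g)\ge0$. It continues along $\pi$ to fixed finite covers of the stars of $\alpha_0,\dots,\alpha_{m-1}$, again with $s(g)\ge0$. The next lemma says that the disagreement at $\alpha_m$ keeps $g$ far from constant.

**Lemma 7.2.** *There is a constant $C$ with the following property. For admissible $h$, parametrize a neck from $h\alpha_m$ to $h\alpha_{m-1}$ by $x\in[0,1]$. Then for every $\lambda\in\mathbb K$,*
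$$s_x(g-\lambda)\le Cx\,\Phi(h\alpha).$$
*Also $s_\alpha(g-\lambda)\le C$. The constant is independent of the sequences $Z_j$ and $\zeta_j$.*

*Proof.* Put $\beta=\alpha_m$, and choose convergent base points $x_j$ in its core. In each chart, $\tau$ is a single-valued holomorphic function of size $O(T_j)$ on the leaf. These functions have bounded differences on overlaps. Near the core end of a neck, the Laurent expansion shows that $\tau$ is exponentially close to a function holomorphic on the disc obtained by filling in the node.

It follows that $\tau-\tau(x_j)$ is bounded on the core. Otherwise, dividing by its maximum would produce a nonconstant holomorphic function on $\Sigma_\beta$ in the limit.

Thus, after translating $\tau_\beta$ by constants, the leaves converge to the graph of a multivalued function $\varphi$ on $\Sigma_\beta$ with logarithmic singularities. The same argument applies to the leaves of $F_j$ through $x_j$ and gives a function $\varphi'$.

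The difference $\varphi-\varphi'$ is independent of the chart. Its differential is a logarithmic form on a common finite cover. This form is nonzero. Indeed, if the two graphs coincided, elements of the two stabilizers with the same image in $G_\beta/\langle t_\beta\rangle$ would be equal. The stabilizers would then be commensurable.

Cauchy's estimate and Lemma 5.3 give $\partial F_j/\partial\tau_\beta=w_\beta+o(1)$. Hence
$$g_j-g_j(x_j)\longrightarrow w_\beta(\varphi-\varphi').$$
At a node leading to $\alpha_{m-1}$ the weight ratios coincide, so this limit is holomorphic there. Its local degree $n\ge1$ is bounded in terms of the topology of the cover. The $n$th Laurent coefficient of $g_j-\lambda_j$ on the neck is bounded away from zero, whatever $\lambda_j$ is. So $s_x(g-\lambda)$ is at most $n$ times the distance from $\beta$.

The covers along $h\pi$ are isomorphic to those along $\pi$, and lengths scale like $\Phi$. This proves the first assertion. The second is immediate if $v(\lambda)<0$, and otherwise follows from the Harnack inequality along $\pi$. Compactness of $\mathcal Z$ gives the uniformity. ∎

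Let $\mathcal O_a$ be the algebra of sequences defined on the stars of all vertices of $\Gamma_a$, each for almost all $j$, with $s$ bounded below. We identify sequences whose difference has $s\equiv+\infty$.

**Lemma 7.3.** *For $f\in\mathcal O_a$, the ratio $s_{X_n}(f)/\Phi(X_n)$ converges almost surely to a constant $\nu(f)\in[0,\infty]$. This is additive on products, and there is $\delta>0$ such that:*

1. *$s_x(f)\ge\inf s(f)+\nu(f)\,\Phi(x)\,\mathbb P_x(X_n\in\Gamma_a\text{ for all }n)$ at each vertex $x$;*
2. *finite values of $\nu$ lie in $\delta\mathbb Z$;*
3. *if $\nu(f_1)=\nu(f_2)<\infty$, then $\nu(f_1-\lambda f_2)>\nu(f_1)$ for some $\lambda\in\mathbb K$.*

*Proof.* By the Harnack inequality, $s$ is either finite at all vertices of $\Gamma_a$ or infinite at all of them. Assume it is finite. Until the chain leaves $\Gamma_a$, the process $(s-\inf s)/\Phi$ is a nonnegative supermartingale. The chain eventually remains in $\Gamma_a$, so the limit exists. It is constant by Lemma 6.1, and Fatou's lemma gives (1). Additivity follows from Lemma 7.1.

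Transition probabilities are bounded below. So almost surely $s/\Phi\to\nu$ uniformly on balls of any fixed radius about $X_n$. On these balls, the chord slopes of $s$ along edges approach the slopes of $\nu\Phi$. The latter take finitely many values and sum to zero at each vertex.

By concavity, the outgoing slopes of $s$ are at least its chord slopes. They are integers, and their sum is nonpositive. So for large $n$ they equal the slopes of $\nu\Phi$, the function $s$ is linear on the edges of the ball, and $f_j$ has no zeros there for almost all $j$. Since $\Phi$ is nonconstant, (2) follows.

For (3), put $r=f_1/f_2$. Along a typical trajectory, $r$ is eventually holomorphic on these balls, and $s(r)$ is a constant $b$ on them. Let $\lambda_\beta\in\mathbb K$ be the value of $r$ at a base point of the core of $\beta$. Then $r-\lambda_\beta$ has a zero in that core. So either $s_\beta(r-\lambda_\beta)=\infty$, or the outgoing slopes sum to at most $-1$. By concavity,
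$$s_\beta(r-\lambda_\beta)\ge b+\Big(\sum_e1/\ell_e\Big)^{-1}\ge b+c\,\Phi(\beta).$$

The mean of $r$ on a circle in a neck is independent of the circle. Hence, for adjacent vertices, $v(\lambda_\beta-\lambda_\gamma)\ge b+c'\Phi(\beta)$. Thus $\lambda_{X_n}$ converges in $\mathbb K$ to some $\lambda$. This limit is shift-invariant and lies in the closure of a countable set, so it is almost surely constant.

At the infinitely many times when $\Phi(X_n)=\min_{l\ge n}\Phi(X_l)$, we have
$$s_{X_n}(f_1-\lambda f_2)\ge s_{X_n}(f_1)+c''\Phi(X_n).$$
This proves (3). ∎

**Proposition 7.4.** *The rank $\rho$ equals $1$.*

*Proof.* Suppose $\rho\ge2$. Choose an admissible $h$ with $\kappa(h)<1$, and put $\Phi_i=\Phi(h^i\alpha)$, so that $\Phi_i\to\infty$.

Choose $a'>a$ so that $\widetilde\Gamma_{a'}$ contains $\pi$, and hence every $h^i\pi$. Let $g'$ be the function constructed with $a'$ in place of $a$. By Lemmas 7.2 and 7.3, subtracting a constant from $g'$ gives $f\in\mathcal O_{a'}$ with $0<\nu(f)<\infty$. By Lemma 7.3(1) and concavity,
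$$s(f)\ge c\,\Phi_i-C_0\quad\text{on the last neck of }h^i\pi,\tag{7.1}$$
with $c>0$ and $C_0$ independent of $i$.

Fix an integer $d$ with $d\delta>\nu(f)$. Consider polynomials $P(z_1,z_2)$ over $\mathbb K$ of degree less than $d$ in $z_1$ and less than $e$ in $z_2$. By Lemma 7.3(2)–(3), each step of the filtration by $\nu$ has codimension at most one. So some nonzero $P$ has $\nu(P(g,f))\ge(de-1)\delta$. Divide $P$ by the highest possible power of $z_2$. Then $P(z_1,0)\ne0$, and $r=P(g,f)\in\mathcal O_a$ satisfies
$$\nu(r)\ge(de-1)\delta-e\,\nu(f).\tag{7.2}$$
The right side tends to infinity with $e$. We now bound $\nu(r)$ independently of $e$. Constants written $C_P$ may depend on $P$ but not on $i$.

Factor $P(z_1,0)$ into linear terms. On the last neck of $h^i\pi$, Lemma 7.2 gives
$$s_x(P(g,0))\le C_P+dCx\,\Phi_i.$$
The difference $r-P(g,0)$ is divisible by $f$, so by (7.1) its valuation is at least $c\,\Phi_i-C_P$.

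Fix $x_0\in(0,1)$ with $dCx_0<c$. For large $i$ we obtain $s_{x_0}(r)\le C_P+dCx_0\Phi_i$. Since $s(r)\ge-C_P$, concavity gives $s_1(r)\le C_P+dC\,\Phi_i$. The Harnack inequality along $h^i\pi$ then gives
$$s_{h^i\alpha}(r)\le C_P+C'd\,\Phi_i,$$
with $C'$ independent of $P$ and $i$.

The probability of remaining in $\Gamma_a$ from $h^i\alpha$ is positive and independent of $i$. Apply Lemma 7.3(1), divide by $\Phi_i$, and let $i\to\infty$. This bounds $\nu(r)$ independently of $P$, contradicting (7.2). ∎

The remaining step is where we use six punctures rather than five.

**Proposition 7.5.** *If $\rho=1$, then $\Omega$ is not faithful.*

*Proof.* The region $\{v_p(w)\le0\}$ has linear growth, and its conductances tend to zero at infinity. A walk started in it therefore returns almost surely to a fixed finite set. Let $\mathcal G$ be the Green function of the metric graph, killed on leaving $\Gamma_a$. It follows that $\mathcal G(\alpha,x)=\mathcal G(x,\alpha)\ge c>0$ throughout this region.

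Let $v(\lambda)\ge0$, and let $m_x$ count the zeros of $g-\lambda$ at $x$. Lemmas 7.1 and 7.2 give
$$\sum_xm_x\,\mathcal G(\alpha,x)\le s_\alpha(g-\lambda)\le C.$$
The sequences $Z_j,\zeta_j,\lambda_j$ were arbitrary. So there is $d_0$ with the following property. For every finite subgraph $W$ of this region, there is a $j$ for which $g_j$ takes each value at most $d_0$ times over $W$, on every leaf and every slice in $\mathcal Z$.

Fix small disjoint balls about the finitely many zero-dimensional strata of $D$. Through every other point and transverse to any given tangent vector, there is a slice, by Bertini's theorem. We may therefore choose $\mathcal Z$ and a smooth probability measure supported on it so that the averaged integration current is a form $\eta$ that is positive definite outside smaller concentric balls.

Take $W$ to be a long stretch of $\Gamma$, and choose $j$ as above. Consider now the unsliced leaves, which have complex dimension two. Let $x\in\widetilde X/K$ be a point of one of them, lying over the middle of $W$. Let $\Xi$ be an irreducible component through $x$ of the level set of $g_j$ in that leaf. This is a complex curve, and Crofton's formula gives $\int_\Xi\eta\le d_0$ over $W$.

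If $\Xi$ reached an end of $W$, it would pass through many points lying outside the chosen balls and over pairwise distant parts of $W$. Near each such point it maps properly onto an analytic curve in a ball of fixed radius in $\overline X$. By Lelong's inequality, each point contributes a fixed positive amount to $\int_\Xi\eta$. For sufficiently long $W$ this is impossible. So $\Xi$ is compact.

Its image in $\overline X$ is an algebraic curve whose fundamental group lies virtually in $K\le H$. As $x$ and $\zeta$ vary, these curves cover an open subset of $X$. Apply Lemma 2.2. ∎

## 8. Proper Actions

**Proposition 8.1.** *Let $\Omega$ be a transitive $G$-set with a commensurated subset that is crossed by a Dehn twist. Then $G$ does not act faithfully on $\Omega$.*

*Proof.* If it did, Proposition 4.3 would put us in the setting of Sections 5–7. Propositions 7.4 and 7.5 then give a contradiction. ∎

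**Theorem 8.2.** *For $n\ge5$, no finite index subgroup of $B_n$ acts metrically properly on a CAT(0) cube complex.*

*Proof.* The pure braid group on five strands is $\mathbb Z\times G$, and it embeds in $B_n$. A metrically proper action of a finite index subgroup induces a metrically proper action of the whole group on a finite product of complexes. So it suffices to treat $G$.

Let $G$ act on a CAT(0) cube complex, and let $A$ be the set of halfspaces containing a vertex $x$. Fix a twist $t=t_\alpha$. Only finitely many $\langle t\rangle$-orbits of halfspaces meet both $A$ and its complement. So only finitely many $G$-orbits $\Omega_1,\dots,\Omega_r$ are crossed by $t$. By Proposition 8.1 and Lemma 2.1, a nontrivial normal subgroup $N_0$ acts trivially on all of them.

Some $g\in N_0$ moves $\alpha$. Otherwise $N_0$ would centralize the normal closure of $t$, and their intersection would be a nontrivial abelian normal subgroup. Hence $g$ commutes with no nontrivial power of $t$, and the elements $t^kgt^{-k}$ are distinct.

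These elements act trivially on $\Omega_1\cup\dots\cup\Omega_r$. Let $A'$ be the part of $A$ in the remaining orbits. On each of the finitely many $\langle t\rangle$-orbits that it divides, $A'$ is finite or cofinite. Thus $|A'\triangle t^kA'|\le C$ for all $k$, and
$$2\,d(x,t^kgt^{-k}x)\le2C+|A\triangle gA|.$$
Infinitely many elements move $x$ a bounded combinatorial distance, and hence a bounded CAT(0) distance. ∎

**Corollary 8.3.** *None of the following groups virtually acts metrically properly on a CAT(0) cube complex: the mapping class group of a sphere with at least six punctures, the mapping class group of the closed surface of genus two, and any Artin group with a standard parabolic subgroup of type $A_4$.*

*Proof.* Each contains a finite index subgroup of $G$. For spheres, use the splitting of the forgetful maps. In genus two, use the Birman–Hilden theorem and virtual torsion-freeness [FM]. A standard parabolic subgroup of type $A_4$ is isomorphic to $B_5$. ∎
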